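\documentclass{article}

\usepackage[centertags]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Intersections of Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a Teichm\"uller curve in $M_2$ intersects infinitely many other
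Teichm\"uller curves if and only if it is an origami curve. In arbitrary genus
we show that, for a Teichm\"uller curve which is not an origami curve, the
factor of the Jacobian with real multiplication accounts for only finitely many
intersections. In particular an algebraically primitive Teichm\"uller curve
meets only finitely many others. An example shows that the criterion for origami
curves fails in genus 3.
\end{abstract}

\vskip 8mm

A Teichm\"uller curve is an algebraic curve in the moduli space $M_g$ that is
swept out by the affine deformations of a translation surface, see Section
\ref{defs}. The origami curves are those whose Veech group is arithmetic
\cite{gj}. Much is known about individual Teichm\"uller curves and about their
number, cf.~\cite{mc}, \cite{bhm}, \cite{efw}. Little is known about their
position relative to each other. Since $M_g$ has dimension at least 3, one does
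not expect two of them to meet.\\[2mm]
Herrlich and Schmith\"usen \cite{hs} discovered that the curve of the quaternion
origami in $M_3$ nevertheless meets infinitely many other origami curves. They
use a second map to an elliptic curve, which is ramified over torsion points
for infinitely many members of the family. This raises the question which
Teichm\"uller curves meet infinitely many others, and whether this can happen
for any other reason.\\[2mm]
Here we answer the question for all Teichm\"uller curves of genus 2, for the
non-arithmetic ones of genus 3, and for the algebraically primitive ones of any
genus. In all these cases the mechanism of \cite{hs} is the only one, see
Theorem~\ref{classes}. In genus 2 the answer is a geometric criterion for
arithmeticity, see Theorem~\ref{genustwo}: \emph{a Teichm\"uller curve in $M_2$
meets infinitely many other Teichm\"uller curves if and only if it is an origami
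curve.}\\[2mm]
Both results follow from Theorem \ref{main}, which holds in every genus. The
Jacobian of the family over a Teichm\"uller curve splits into the factor that
carries the translation structure and a complement. For a non-arithmetic curve
we show that all but finitely many intersections come from 1-forms on the
complement. We do not describe the intersections coming from a complement of
dimension greater than one, so the question remains open in general.\\[2mm]
The proof follows the strategy of Pila and Zannier \cite{pz}. It needs two
height bounds, which we prove in Section \ref{heights}. The first one comes from
the gap between the first two Lyapunov exponents. This gap takes the place of
the asymmetry hypothesis that Habegger \cite{ha} introduced for curves in a
product of modular curves, see also \cite{hp1} and \cite{orr}. The second one is
a version of the argument of Dem'janenko and Manin which is uniform both in the
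curve and in the degree of its map to an elliptic curve. Unlikely intersections
were applied to Teichm\"uller curves before in \cite{bhm}, in order to bound
their number. Related questions on special points in strata are studied in
\cite{kl}.

\section{The family over a Teichm\"uller curve}

In \ref{defs} we fix the notation and recall M\"oller's theorems on the
Jacobian. The monodromy is treated in \ref{mono}. In \ref{flat} we determine the
intersections caused by 1-forms that lie in a flat plane.

\subsection{Veech forms and their Jacobians}
\label{defs}

Let $X$ be a compact Riemann surface of genus $g\ge2$ with Jacobian $J$. We
identify the elements of $\End^0(J)=\End(J)\otimes\QQ$ with the endomorphisms of
the Hodge structure $H^1(X,\QQ)$. We write $T^\dagger$ for the adjoint of $T$
with respect to the intersection form, and $\|T\|^2={\rm Tr}(TT^\dagger)$. A
\emph{projector} is a self-adjoint idempotent. Put
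\[ j:X\to J,\qquad j(z)=[(2g-2)z-K_X]. \]
If $z_1,\dots,z_{2g-2}$ are the zeros of a holomorphic 1-form, then the $j(z_i)$
span the same subspace of $J\otimes\QQ$ as the differences $[z_i-z_l]$. We say
that $Tj(z)$ is torsion if it vanishes in $J\otimes\QQ$.\\[2mm]
A holomorphic 1-form $\eta\ne0$ is a \emph{Veech form} if the Veech group of the
translation surface $(X,\eta)$ is a lattice in $\SL_2(\RR)$. The image in $M_g$
of its $\SL_2(\RR)$-orbit is then a \emph{Teichm\"uller curve}. We do not
consider curves generated by quadratic differentials that are not squares. The
curve is an origami curve if and only if the trace field $K_\eta$ of the Veech
group is $\QQ$, see \cite{gj}. It is \emph{algebraically primitive} if
$[K_\eta:\QQ]=g$.\\[2mm]
Let $W_\eta$ be the smallest subspace of $H^1(X,\QQ)$ whose complexification
contains $\eta$. For a Veech form M\"oller proved the following in \cite{m1} and
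\cite{m2}.
\begin{itemize}
\item[(M1)] $W_\eta$ is a sub-Hodge structure of dimension $2[K_\eta:\QQ]$. The
field $K_\eta$ is totally real and acts on $W_\eta$ by self-adjoint
endomorphisms, with $\eta$ as an eigenform.
\item[(M2)] If $e_\eta$ is the projector onto $W_\eta$, then $e_\eta j(z)$ is
torsion for every zero $z$ of $\eta$.
\end{itemize}
Extend a nonzero generator of $K_\eta$ by zero on $W_\eta^\perp$. This gives a
self-adjoint $T_\eta\in\End^0(J)$ for which $\CC\eta$ is a full eigenspace in
$H^{1,0}(X)$.\\[2mm]
From now on we fix a Teichm\"uller curve $C\subset M_g$ with trace field $K$ of
degree $r$. Let $B=\HH/\Gamma$ be the normalization of a component of its
preimage in the moduli space with level 3 structure. It carries a family
$\cX\to B$ with fibres $X_x$ and Jacobians $J_x$, which extends to a stable
family over the completion $\bar B$. The form $\omega_x$ on $X_x$ that generates
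$C$ is given up to a scalar. By \cite{m1} we have orthogonal decompositions of
variations of Hodge structure
\[ H^1(X_x,\QQ)=W\oplus U,\qquad W\otimes\RR=L_1\oplus\dots\oplus L_r . \]
Here $W=W_{\omega_x}$, the plane $L_1$ is spanned by the real and imaginary
parts of $\omega_x$, and the $L_i$ are its Galois conjugates. The family is
defined over a number field $k$, see \cite{m1}, \cite{mr}. We choose $k$ so
large that the cusps and the endomorphisms of the generic Jacobian are defined
over $k$, and that $k$ contains the conjugates of $K$.

\subsection{The monodromy}
\label{mono}

Let $G$ be the identity component of the Zariski closure of the monodromy group
on $H^1(X_x,\CC)$. The next statement is known, cf.~\cite{efw}. We include the
short proof.

\begin{prop}\label{monodromy}
$G$ contains $\SL(L_1)\times\dots\times\SL(L_r)\times\{{\rm id}_U\}$. If $g=2$
and $r=1$, then $G=\SL(L_1)\times\SL(U)$.
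\end{prop}
\begin{proof}
By Deligne's theorem $G$ is semisimple, and it maps onto $\SL(L_1)$. Write
$G=S\cdot S'$ as an almost direct product, where $S\cong\SL_2$ and $S'$ acts
trivially on $L_1$. Take a pseudo-Anosov element of $\Gamma$ that acts as
$ss'\in G$, and let $\lambda$ be its dilatation. By \cite[Thm.~5.3]{mc} all its
eigenvalues on $L_1^\perp$ have absolute value less than $\lambda$.

Suppose that $S$ acts nontrivially on $L_1^\perp$. Then $L_1^\perp\otimes\CC$
contains a representation ${\rm Sym}^nL_1\otimes V$ with $n\ge1$. As $s'$ has
determinant 1 on $V$, we find an eigenvalue of absolute value at least
$\lambda$, a contradiction. Thus $S=\SL(L_1)\times\{{\rm id}\}$. Since $G$ is
defined over $\QQ$, the first claim follows.

For $g=2$ and $r=1$ the Lyapunov exponent of $U$ is positive \cite{ba}. Hence
the semisimple group $G$ acts nontrivially on $U$ and maps onto $\SL(U)$.
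\end{proof}

We call $x\in B$ \emph{exceptional} if some endomorphism of $J_x$ does not
preserve the line $\CC\omega_x$, or equivalently the plane $L_1$.

Exceptional points are algebraic. Indeed, a rational endomorphism that respects
the Hodge structure at all $\tau\in\HH$ has a finite $\Gamma$-orbit. So it
commutes with $G$ and preserves $L_1$. Therefore the set of exceptional points is
countable, and it is invariant under ${\rm Aut}(\CC/k)$.

\subsection{Forms in a flat plane}
\label{flat}

\begin{prop}\label{rigid}
Let $V\ne L_1$ be a flat real sub-Hodge structure of dimension 2 over a disk in
$\HH$. Let $\eta_\tau$ span $V^{1,0}$, and assume that the orders of its zeros
are constant. Then the relative periods of $\eta_\tau$ are not all given by
constant real linear combinations of its absolute periods.
\end{prop}
\begin{proof}
Otherwise the period coordinates of all $(X_\tau,\eta_\tau)$ lie in the complex
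span of ${\rm Re}\,\eta_{\tau_0}$ and ${\rm Im}\,\eta_{\tau_0}$. For $\tau$ near
$\tau_0$ the surface $(X_\tau,\eta_\tau)$ is then an affine deformation of
$(X_{\tau_0},\eta_{\tau_0})$. By Teichm\"uller's uniqueness theorem
$\eta_{\tau_0}^2$ is proportional to $\omega_{\tau_0}^2$, so $V=L_1$.
\end{proof}

We shall use the relative Manin--Mumford theorem for curves, see \cite{mz} and
\cite{gh}:
\begin{itemize}
\item[(MM)] Let $s$ be a section of an abelian scheme of relative dimension at
least 2 over a complex curve. If the multiples of $s$ are Zariski dense in the
total space, then $s(x)$ is torsion for only finitely many $x$.
\end{itemize}

\begin{prop}\label{conj}
For $2\le i\le r$ there are only finitely many $x\in B$ at which $L_i^{1,0}$ is
spanned by a Veech form.
\end{prop}
\begin{proof}
Let $\eta$ span $L_i^{1,0}$. Then $W_\eta=W$. Let $A$ be the corresponding
abelian subscheme of the Jacobian and $e$ its projector. After a finite base
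change the zeros $z$ of $\eta$ are sections, and so is a suitable multiple of
$ej(z)$. By Proposition \ref{monodromy} the generic fibre of $A$ is
geometrically simple. If there were infinitely many $x$, then (M2) and (MM)
would show that all $ej(z)$ are identically torsion. This contradicts
Proposition \ref{rigid}.
\end{proof}

Now let $V\subset U$ be a rational subvariation of dimension 2. It corresponds to
a family of maps from the $X_x$ to elliptic curves $E_x$, and $V^{1,0}$ is spanned
by the pullback $\eta_x$ of the invariant differential. After a finite base change
the differences of the branch points are sections of $E$. We denote by $\rho(V)$
the rank of the $\End(E)$-module which they generate.

\begin{prop}\label{elliptic}
\mbox{\bf a)} $\rho(V)\ge1$.\\
\mbox{\bf b)} If $\rho(V)=1$, then $\eta_x$ generates an origami curve for a dense
set of $x\in B$, and infinitely many different origami curves occur.\\
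\mbox{\bf c)} If $\rho(V)\ge2$, then $\eta_x$ is a Veech form for only finitely
many $x$.
\end{prop}
\begin{proof}
If $\eta_x$ is a Veech form, the differences of the branch points are torsion by
(M2). Conversely, if they are torsion, composition with an isogeny gives a
covering with one branch point. So $\eta_x$ generates an origami curve. Now a)
follows from Proposition~\ref{rigid}, and c) from (MM) applied to $E\times E$.

For b) let $s$ be a section that generates the module up to finite index. Write
$s$ locally in the real coordinates given by a basis of the period lattice. This
defines a real analytic map to $\RR^2$, which is nonconstant by Proposition
\ref{rigid}. The kernel of its differential is a complex subspace, so the map has
rank 2 on a dense open set. Hence it takes rational values on a dense set.

As $s$ is not torsion, the orders of the points $s(x)$ so obtained are
unbounded. Then so is the index of the absolute periods of $\eta_x$ in the
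relative ones. This index is constant on $\GL_2^+(\RR)$-orbits, and a
Teichm\"uller curve determines its orbit.
\end{proof}

Part b) is the argument of \cite{hs} in general form. There the four branch
points form an orbit under the units of $\End(E)=\ZZ[i]$.

\section{Heights}
\label{heights}

We first treat a single Riemann surface (\ref{single}). Then we bound the height
of exceptional points (\ref{exc}) and of the Veech forms on the corresponding
fibres (\ref{pairs}). The letter $h$ stands for absolute logarithmic heights, and
$\hh$ for the N\'eron--Tate height of a Jacobian with its principal polarization.

\subsection{A single Riemann surface}
\label{single}

Let $X$ be defined over $\Qbar$ and let $T\in\End^0(J)$. The degree of
$T^*\Theta$ on the Abel--Jacobi curve is $\frac12\|T\|^2$. Hence there is a
constant $a>0$, depending only on $g$, such that
\begin{equation}\label{degree}
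z\mapsto\hh(Tj(z))\ \mbox{ is a height on $X$ for a $\QQ$-divisor of degree }
\tfrac a2\|T\|^2 .
\end{equation}

\begin{prop}\label{onesurface}
A curve $X$ over $\Qbar$ carries only finitely many Veech forms up to scalars.
\end{prop}
\begin{proof}
We follow Dem'janenko and Manin. Let $h_X$ be a height of degree 1 on $X$. By
(\ref{degree}) the quadratic forms $T\mapsto\hh(Tj(z))/h_X(z)$ on
$\End(J)\otimes\RR$ converge to $\frac a2\|T\|^2$ as $h_X(z)\to\infty$. So they
are positive definite for large $h_X(z)$. By (M2) the zeros of Veech forms
therefore have bounded height.

They also have bounded degree, because $\CC\eta$ is an eigenspace of $T_\eta$ for
an eigenvalue of degree at most $g$, and all endomorphisms are defined over one
number field. Northcott's theorem finishes the proof.
\end{proof}

\subsection{Exceptional points}
\label{exc}

Let $\cE$ be the Hodge bundle of the stable family over $\bar B$. It splits over
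$k$ as $\cE=\cL\oplus\cE'$, where $\cL$ is spanned by $\omega$ and $\cE'$ belongs
to $L_1^\perp$. The degree of $\cL$ is $-\chi(B)/2>0$. We fix a height $h\ge1$ on
$\bar B$ for $\cL$, and put $d(x)=[k(x):k]$. The letters $c$ and $\kappa$ denote
positive constants that depend only on the family and may change from line to
line. We quote three results.
\begin{itemize}
\item[(H1)] Every subbundle of $\cE'$ has slope at most $\lambda_2\deg\cL$, where
$\lambda_2$ is the top Lyapunov exponent of $L_1^\perp$, see \cite{ekmz}. By
\cite{fo} we have $\lambda_2<1$.
\item[(H2)] Let $J$ be principally polarized of dimension $g$ over a number field
of degree $d$, with stable Faltings height $h_F$. Then $\End^0(J)$ has a basis of
elements $T\in\End(J)$ with $\|T\|\le c\max(d,h_F)^\kappa$, see \cite{mw},
\cite{gr}. All endomorphisms are defined over an extension of degree bounded in
terms of $g$.
\item[(H3)] In the same situation every torsion point rational over that number
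field has order at most $c\max(d,h_F)^\kappa$, see \cite[Prop.~2.9]{re}.
\end{itemize}
We also fix a basis of $H^1(X,\ZZ)$ over $\HH$, and a fundamental polygon
$F\subset\HH$ for $\Gamma$ with finitely many sides.

\begin{prop}\label{bound}
Let $x$ be exceptional and $d=d(x)$.\\[1mm]
\mbox{\bf a)} $h(x)\le c\log 2d$.\\
\mbox{\bf b)} $\End^0(J_x)$ has a basis of elements $T\in\End(J_x)$ with
$\|T\|\le cd^\kappa$.\\
\mbox{\bf c)} At a point of $F$ above $x$, the integer matrix of any
$T\in\End(J_x)$ has entries of absolute value at most $cd^\kappa\|T\|$.
\end{prop}
\begin{proof}
At every place $v$ the fibre $\cE_x$ has a natural norm. At finite places it is
given by the semistable model, and at infinite places it is the Hodge norm. An
endomorphism $T$ has operator norm at most 1 in the first case and at most
$\|T\|$ in the second.

We compare these norms with a fixed adelic metric $|\cdot|_v$ on $\cE$, as in
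\cite[\S3]{fa}. At a finite place they differ by a factor bounded independently
of $x$, and for almost all places they agree. At an infinite place the factor is
at most $c(1+\log^+|1/q(x)|_v)^\kappa$, where $q$ is an algebraic local parameter
at the nearest cusp. By concavity of the logarithm, these factors contribute at
most $c\log 2h(x)$ to a height. In particular $h_F(J_x)\le c\,h(x)$.

Let $T\in\End(J_x)$ not preserve $\CC\omega_x$. Its component
$t\in\Hom(\cL,\cE')_x$ is nonzero. With the usual weights $n_v$ we obtain
\[ \sum_v n_v\log|t|_v\le\log\|T\|+c\log 2h(x). \]
The left hand side is the height of the point $[t]$ for the bundle
$\mathcal O(1)$ on the space of lines in $\Hom(\cL,\cE')$. By (H1) every
subbundle of $\Hom(\cL,\cE')$ has negative degree. So its dual is ample by
Hartshorne's criterion, which means that $\mathcal O(1)$ is ample. An ample
height dominates the pullback of $h$. Absorbing the logarithmic term we get
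\[ h(x)\le c(1+\log\|T\|). \]
We may take $T$ from the basis in (H2). Then $h(x)\le c\log(2d\,h(x))$, which gives
a), and b) follows from (H2).

For c) note that the Hodge norm on $H^1(X,\RR)$ at a point of $F$ differs from a
fixed norm by a factor of the same shape as above. By Liouville's inequality
$\log^+|1/q(x)|\le c\,d\,h(x)$.
\end{proof}

The comparison of norms also shows the following. In a frame of $\cE$ over a
fixed Zariski open set containing $x$, the entries of the matrix of a nonzero
$T\in\End(J_x)$ have height at most
\begin{equation}\label{matrix}
c\,(h(x)+\log\|T\|).
\end{equation}

\subsection{Special pairs}
\label{pairs}

In this subsection we assume $r=2$ or $g=2$. If $r=2$ we put $W_0=W$. If $g=2$
and $r=1$ we put $L_2=U\otimes\RR$ and $W_0=H^1(X_x,\QQ)$. In both cases
$W_0\otimes\RR=L_1\oplus L_2$, and $G$ acts on it as $\SL(L_1)\times\SL(L_2)$.
Let $e$ be the projector onto $W_0$.\\[2mm]
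Let $\eta\in W_0^{1,0}$ be a form on $X_x$ whose components in $L_1$ and $L_2$ are
both nonzero. We call $(x,\eta)$ a \emph{special pair} if
\begin{itemize}
\item[(i)] $\eta$ is an eigenform of a nonscalar self-adjoint endomorphism $S$ of
the Hodge structure $W_0$, and
\item[(ii)] $e_\eta j(z)$ is torsion for every zero $z$ of $\eta$.
\end{itemize}
If the eigenvalue in (i) is irrational, then $W_\eta=W_0$. Otherwise $W_\eta$ is a
two-dimensional eigenspace of $S$. So $e_\eta$ is defined in both cases, and the
conjugates over $k$ of a special pair are special.

If $S$ preserved $L_1$, it would preserve $L_2$ and act on both planes by the same
scalar. Hence $x$ is exceptional. In contrast to the case $r\ge3$, being
exceptional is only one condition on $x$ here, and we have to make use of (ii).
This requires a bound for the height of $\eta$, for which we need an elementary
estimate.

\begin{prop}\label{roots}
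Let $\Psi:\PP^1\to\PP^N$ be a morphism of degree $m$ over $\Qbar$. Then
\[ h(\Psi(t))\le m\,h(t)+\sup_\zeta h(\Psi(\zeta))+2m\log2 \]
for all $t\in\PP^1(\Qbar)$, where $\zeta$ runs over the roots of unity.
\end{prop}
\begin{proof}
Write $\Psi=(\Psi_0:\dots:\Psi_N)$ with coprime polynomials over a number field.
Let $|\Psi|_v$ be the largest absolute value of a coefficient, and put
$h(\Psi)=\sum n_v\log|\Psi|_v$. Then $h(\Psi(t))\le m\,h(t)+h(\Psi)+m\log2$.

For a large prime $\ell$ the primitive $\ell$-th roots of unity $\zeta$ are
conjugate over that field. So $h(\Psi(\zeta))$ is the weighted sum over $v$ of
the averages of $\log\max_i|\Psi_i(\zeta)|_v$. Outside a fixed finite set of
places all terms are equal to $\log|\Psi|_v=0$. At the remaining finite places
they are bounded, and all but at most $m$ of them equal $\log|\Psi|_v$, because
the $\zeta$ have distinct reductions. At an infinite place the averages converge
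to the integral over the unit circle, which is at least $\log|\Psi|_v-m\log2$ by
Mahler's inequality. Thus $h(\Psi)\le\sup_\zeta h(\Psi(\zeta))+m\log2$.
\end{proof}

Cover $B$ by finitely many affine open sets over which $W_0^{1,0}$ has a frame.
On each of them the lines in $W_0^{1,0}$ are written as $\CC\eta_t$ with
$t\in\PP^1$.

\begin{prop}\label{formheight}
If $(x,\eta_t)$ is a special pair, then $h(t)\le c\,h(x)$.
\end{prop}
\begin{proof}
For a projector $p\in\End^0(J_x)$ and any $u\in\PP^1(\Qbar)$ put
\[ \Lambda_p(u)=\sum_{z\in\dv\eta_u}\hh(pj(z))\ \ge0, \]
where zeros are counted with multiplicity.

The projector $e$ is defined on the whole family. Choose a multiple of $e$ that is
an endomorphism, and a projective embedding of the relative Jacobian by a
symmetric bundle representing a multiple of the polarization. The Chow form of the
image of $\dv\eta_u$ is then a morphism in $(x,u)$. Its height is a fixed multiple
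of $h(u)$ up to $O(h(x))$. Moreover the N\'eron--Tate height and the suitably
normalized naive height differ by $O(h(x))$, see \cite[Thm.~A]{si}. A general
point of $X_x$ lies in exactly one of the divisors $\dv\eta_u$, and $\|e\|^2=4$.
So (\ref{degree}) determines the multiple, and we obtain
\begin{equation}\label{total}
|\Lambda_e(u)-2a\,h(u)|\le c\,h(x).
\end{equation}
If $e_{\eta_t}=e$, then $\Lambda_e(t)=0$ by (ii) and we are done.

Otherwise $p=e-e_{\eta_t}$ is a projector with $\|p\|^2=2$. Since the two
projectors are orthogonal, $\Lambda_e=\Lambda_p+\Lambda_{e_{\eta_t}}$. Hence
$\Lambda_p\le\Lambda_e$ everywhere, with equality at $t$. A multiple of $pj$ is a
morphism $\varphi$ from $X_x$ to an elliptic curve. Let $\wp$ be a Weierstrass
coordinate on it, and put $\psi_n=\wp\circ[n]\circ\varphi$. For some $b>0$ we have
\[ h(\psi_n(z))=bn^2\,\hh(pj(z))+O(1)\qquad\mbox{and}\qquad\deg\psi_n=abn^2 . \]
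The error term depends on $x$ and $p$, but not on $n$ or $z$.

Let $\Psi_n(u)\in\PP^{2g-2}$ be the binary form whose roots are the values of
$\psi_n$ on $\dv\eta_u$. Then $\Psi_n$ is a morphism of degree $abn^2$, and
$h(\Psi_n(u))=bn^2\Lambda_p(u)+O(1)$. We apply Proposition~\ref{roots}, divide by
$bn^2$ and let $n$ tend to infinity. The error terms disappear, and with
(\ref{total}) we get
\[ \Lambda_p(t)\le a\,h(t)+\sup_\zeta\Lambda_e(\zeta)+2a\log2
   \le a\,h(t)+c\,h(x). \]
On the other hand $\Lambda_p(t)=\Lambda_e(t)\ge2a\,h(t)-c\,h(x)$.
\end{proof}

\begin{prop}\label{complexity}
Let $(x,\eta)$ be a special pair and $d=d(x)$. Then $S$ in {\rm(i)} can be chosen
in $\End(J_x)$ with $\|S\|\le cd^\kappa$. For every zero $z$ of $\eta$ there is a
positive integer $n\le cd^\kappa$ with $ne_\eta\in\End(J_x)$ and
$ne_\eta j(z)=0$.
\end{prop}
\begin{proof}
Let $T_1,\dots,T_m$ be the basis from Proposition \ref{bound}, so $m\le4g^2$. Let
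$S_i$ be a fixed multiple of $e(T_i+T_i^\dagger)e$ that is integral. The $S_i$ span
the self-adjoint endomorphisms of $W_0$.

The condition that $\sum a_iS_i$ preserves $\CC\eta$ is one linear equation in the
$a_i$. By (\ref{matrix}) and Propositions \ref{bound} and \ref{formheight} it has
height at most $c\log2d$. Its rational solutions span the intersection of the
conjugate hyperplanes, and at most $m$ conjugates are needed to cut out this
intersection. Hence the space of rational solutions has height at most $c\log2d$.
So it is spanned by integer vectors with entries at most $cd^\kappa$. One of them
gives a nonscalar $S$.

Either $e_\eta=e$, or $S$ has two integer eigenvalues $\mu,\mu'$ on $W_0$ and
$e_\eta=(S-\mu'e)/(\mu-\mu')$. Thus $n_0e_\eta\in\End(J_x)$ for some positive
$n_0\le cd^\kappa$. The torsion point $n_0e_\eta j(z)$ is defined over a field of
degree at most $cd$, and (H3) bounds its order.
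\end{proof}

\section{Intersecting Teichm\"uller curves}

In \ref{count} and \ref{special} we turn the bounds of Section \ref{heights} into
finiteness statements. The theorems are proved in \ref{results}, and the example
in genus 3 is given in \ref{example}.

\subsection{Fibres with additional endomorphisms}
\label{count}

Definable will mean definable in $\RR_{\rm an,exp}$. The map $F\to B$, the periods
over $F$, and the exponential map from $F\times[0,1]^{2g}$ to the relative
Jacobian are definable, cf.~\cite{ps}. We use the Pila--Wilkie theorem in the form
of \cite[Cor.~7.2]{hp2}:
\begin{itemize}
\item[(PW)] Let $Z\subset\RR^m\times F$ be definable and $\varepsilon>0$. Then
there is $c'$ with the following property. Suppose that there are more than
$c'H^\varepsilon$ different $\tau$ for which $Z$ contains a point $(w,\tau)$, where
the coordinates of $w$ are algebraic of degree at most 4 and of multiplicative
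height at most $H$. Then $Z$ contains a definable path $(w(s),\tau(s))$ with $w$
semialgebraic and $\tau$ nonconstant.
\end{itemize}
The next proposition is an instance of the Zilber--Pink conjecture. For families
with a totally degenerate fibre, height bounds of this type can also be obtained
from Andr\'e's $G$-function method, cf.~\cite{do}.

\begin{prop}\label{endo}
If $r\ge3$, there are only finitely many exceptional points. If $r=2$, there are
only finitely many $x$ such that $\End(J_x)$ does not preserve $W$.
\end{prop}
\begin{proof}
Put $L_0=U\otimes\RR$ and $f_i(\tau)=L_i^{1,0}\subset L_i\otimes\CC$. The Zariski
closure $Y$ of the image of $f=(f_0,\dots,f_r)$ in the product of the
Grassmannians is invariant under $G$. By Proposition \ref{monodromy} it has the
form $Y_0\times(\PP^1)^r$. For an endomorphism $T$ of $H^1(X,\RR)$ let
$T_{il}:L_i\to L_l$ be its components.

Let $T$ be rational. If $T$ does not preserve $L_1$, then by Galois conjugation it
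preserves none of $L_1,\dots,L_r$. If it does not preserve $W$, then $T_{i0}\ne0$
for all $i\ge1$. So at a point $x$ as in the statement, some element $T$ of the
basis in Proposition~\ref{bound} has the following property:
\begin{equation}\label{links}
T_{1l}\ne0\ \mbox{ and }\ T_{il'}\ne0\quad\mbox{for some }
l\ne1,\ \ i\notin\{0,1,l\},\ \ l'\ne i .
\end{equation}
Let $Z$ be the definable set of pairs $(T,\tau)$ such that $\tau\in F$ and $T$ is a
real endomorphism that satisfies (\ref{links}) and respects the Hodge structure at
$\tau$.

Suppose there are infinitely many $x$. By Proposition \ref{bound}~a) and
Northcott's theorem $d(x)$ is unbounded. The $d(x)$ conjugates of $x$ give points
of $Z$ with different $\tau$ and with integer matrices of size at most
$c\,d(x)^\kappa$. By (PW) we obtain a path $(T(s),\tau(s))$ in $Z$. After
restricting it we may assume that the indices in (\ref{links}) are constant, that
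$T(s)$ lies on a complex algebraic curve, and that $\tau$ is still nonconstant.

A nonzero morphism of real Hodge structures from a plane of weight one is
injective. Along the path we therefore have
\[ f_1=T_{1l}^{-1}(f_l)\qquad\mbox{and}\qquad f_i=T_{il'}^{-1}(f_{l'}). \]
Thus $f_1$ and $f_i$ are determined algebraically by $T$ and the other components
of $f$. The image of the path under $f$ then lies in a subvariety of dimension at
most $1+(\dim Y-2)$. By the identity theorem it is Zariski dense in $Y$, a
contradiction.
\end{proof}

\subsection{Finiteness of special pairs}
\label{special}

We need the Ax--Schanuel theorem of \cite[Thm.~A]{bcfn} in the following form.
\begin{itemize}
\item[(AS)] Let $Y$ be a smooth irreducible complex variety with a flat algebraic
vector bundle, whose differential Galois group $G'$ is connected with perfect Lie
algebra. Let $y(s)$ be a nonconstant holomorphic germ with Zariski dense image in
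$Y$, and $P(s)$ a fundamental matrix along it in an algebraic frame. Then
$\CC(y(s),P(s))$ has transcendence degree at least $\dim G'+1$ over $\CC$.
\end{itemize}
The hypothesis in \cite{bcfn} is that no proper analytic subgroup of $G'$ is
Zariski dense. This holds here, since the Lie algebra of a Zariski dense subgroup
contains the derived algebra. For a Gauss--Manin connection, $G'$ is the Zariski
closure of the monodromy group.

\begin{prop}\label{finitepairs}
If $r=2$ or $g=2$, only finitely many $x\in B$ belong to a special pair.
\end{prop}
\begin{proof}
Consider the triples $y=(x,\CC\eta,z)$ with $\eta\in W_0^{1,0}$ and $\eta(z)=0$. Let
$\cD$ be the irreducible component that maps birationally onto $\cX$. It is a
surface, finite and surjective over the bundle of lines in $W_0^{1,0}$.

Fix bases of $L_1$ and $L_2$ defined over $K$. Let $Z$ be the set of $(M,b,\tau)$,
with $M:L_1\to L_2$ an isomorphism, $b:L_1\to\RR$ linear and $\tau\in F$, for which
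there are $y=(x,\CC\eta,z)\in\cD$ and $\beta\in[0,1]^{2g}\subset H_1(X,\RR)$ such
that
\begin{itemize}
\item[--] $\tau$ lies above $x$, and $\beta$ maps to $j(z)$ in $J_x$;
\item[--] the components of $\eta=\omega_1+\omega_2$ satisfy
$[\omega_2]=M[\omega_1]$;
\item[--] $b(v)=\beta(v+Mv)$ for all $v\in L_1$.
\end{itemize}
This set is definable.

A special pair lifts to $\cD$ and gives a point of $Z$. Here the graph of $M$ is
the plane spanned by ${\rm Re}\,\eta$ and ${\rm Im}\,\eta$, which is an eigenspace
of $S$. Let $d=d(x)$, and take $S$ and $n$ from Proposition \ref{complexity}. By
Proposition \ref{bound}~c) the entries of $M$ are algebraic of degree at most 4 and
of multiplicative height at most $cd^\kappa$. The graph of $M$ lies in
$W_\eta\otimes\RR$, so in the formula for $b$ we may replace $\beta$ by
$e_\eta\beta$. As $ne_\eta\beta$ is an integer vector of size at most $cd^\kappa$,
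the same bounds hold for $b$.

Suppose there are infinitely many $x$. As before $d(x)$ is unbounded, and we apply
(PW) to the conjugates of a special pair. By definable choice we lift the resulting
path to a path $(M,b,\tau,y,\beta)(s)$. We restrict it to an interval on which it is
real analytic and $\tau$ is nonconstant, and extend it to a holomorphic germ. The
entries of $M$ and $b$ generate a field of transcendence degree at most 1. The
Zariski closure $Y$ of the germ $y(s)$ is irreducible and dominates $B$. So $Y$ is a
curve or $Y=\cD$.

On a smooth Zariski open part of $Y$ choose an algebraic section
$\eta=\omega_1+\omega_2$ of the line $\CC\eta$. Complete $\omega_i$ to an algebraic
frame $\omega_i,\omega_i'$ of the flat bundle belonging to $L_i$, such that the period
matrix $P_i$ has determinant 1. Along the germ the first row of $P_2$ is determined
by $M$ and $P_1$. Hence
\begin{equation}\label{trdeg}
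{\rm trdeg}\ \CC(M,b,P_1,P_2)\le1+3+1=5 .
\end{equation}

If $Y$ is a curve, then $\CC(y,P_1,P_2)$ has transcendence degree at most 6. But
the monodromy of $W_0$ on $Y$ is Zariski dense in $\SL_2\times\SL_2$, so (AS) gives
at least 7.

If $Y=\cD$, we use the preimage of $W_0$ in the relative cohomology
$H^1(J_x,\{0,j(z)\})$. This is a local system of rank 5 on an open part of $\cD$. Its
periods are $P_1$, $P_2$ and four integrals $p_1,p_1',p_2,p_2'$ from $0$ to $j(z)$.
Moving $z$ along a loop in $X_x$ adds $2g-2$ times this loop to the path of
integration. Therefore $G'=(\SL_2\times\SL_2)\ltimes\CC^4$. This group has dimension
10 and a perfect Lie algebra. By (AS) the periods and $y$ generate a field of
transcendence degree at least 11. But along the germ we have
\[ p_1+p_2=\beta([\eta])=b([\omega_1]). \]
With (\ref{trdeg}) this bounds the transcendence degree by $2+5+3=10$, again a
contradiction.
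\end{proof}

\subsection{The main results}
\label{results}

\begin{thm}\label{main}
Let $C\subset M_g$ be a Teichm\"uller curve, and assume that $C$ is not an origami
curve or that $g=2$. Then there are only finitely many pairs $(x,\CC\eta)$ such that
$\eta$ is a Veech form on $X_x$ which lies neither in $\CC\omega_x$ nor in
$U^{1,0}$.
\end{thm}
\begin{proof}
By Proposition \ref{conj} we may disregard the forms in $L_2^{1,0},\dots,L_r^{1,0}$.
Then $\eta$ has at least two nonzero components in
$L_1\oplus\dots\oplus L_r\oplus U$.

If $T_\eta$ preserved $L_1$, it would preserve all $L_i$ because it is rational, and
$U$ because it is self-adjoint. All components of $\eta$ would then lie in the
eigenspace $\CC\eta$. So $x$ is exceptional, and in particular algebraic. By
Proposition \ref{onesurface} it suffices to show that only finitely many $x$ occur.

For $r\ge3$ this is Proposition \ref{endo}. For $r=2$ the same proposition allows us
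to assume that $T_\eta$ preserves $W$, and hence $U$. Then $\eta\in W^{1,0}$. Thus
for $r=2$, as well as for $g=2$ and $r=1$, the form $\eta$ lies in $W_0^{1,0}$. By
(M1) and (M2) the pair $(x,\eta)$ is special, and Proposition \ref{finitepairs}
applies.
\end{proof}

Every Teichm\"uller curve $C'\ne C$ that meets $C$ is generated by a Veech form
$\eta\notin\CC\omega_x$ on some fibre $X_x$. Together with Proposition \ref{elliptic}
we obtain:

\begin{thm}\label{classes}
\mbox{\bf a)} An algebraically primitive Teichm\"uller curve meets only finitely many
other Teichm\"uller curves.\\[1mm]
\mbox{\bf b)} Let $C\subset M_g$ have a trace field of degree $g-1$, so that $U$
belongs to a family of maps to elliptic curves. Then $C$ meets infinitely many other
Teichm\"uller curves if and only if $\rho(U)=1$. In this case all but finitely many of
them are origami curves obtained from these maps.
\end{thm}
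\begin{proof}
Theorem \ref{main} applies in both cases, since $r\ge2$ or $g=2$. In a) we have $U=0$.
In b) the forms in $U^{1,0}$ are treated by Proposition \ref{elliptic}.
\end{proof}

This covers all Teichm\"uller curves of genus 2, and all those of genus 3 which are
not origami curves.

\begin{thm}\label{genustwo}
A Teichm\"uller curve $C\subset M_2$ meets infinitely many other Teichm\"uller curves
if and only if it is an origami curve. In this case the intersection points are dense
in $C$.
\end{thm}
\begin{proof}
If $C$ is not an origami curve, it is algebraically primitive and Theorem
\ref{classes}~a) applies. If it is an origami curve, then $U$ has dimension 2. A map
from a curve of genus 2 to an elliptic curve has at most two branch points, so
$\rho(U)\le1$. The claim follows from Proposition \ref{elliptic}~a) and b).
\end{proof}

\subsection{A double covering of the octagon}
\label{example}

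Finally we show that the complement $U$ cannot be omitted from Theorem \ref{main}. Put
$Q(w)=w^4-4w^2+2$, so that $Q(u+u^{-1})=u^4+u^{-4}$.

\begin{prop}
The curves
\[ X_t:\quad y^2=Q(s^2-2)-t,\qquad t\ne\pm2, \]
lie on a Teichm\"uller curve in $M_3$ with trace field $\QQ(\sqrt2)$. It meets
infinitely many origami curves.
\end{prop}
\begin{proof}
The map $(s,y)\mapsto(w,y_1)=(s^2-2,sy)$ is an unramified double covering of
\[ Y_t:\quad y_1^2=(w+2)(Q(w)-t). \]
This is the known family of the regular octagon, cf.~\cite{lo}. We check what we need.
The curve $v^2=u(u^8-tu^4+1)$ has the automorphisms
\[ \alpha(u,v)=(iu,e^{\pi i/4}v)\qquad\mbox{and}\qquad\iota(u,v)=(1/u,v/u^5), \]
with $\iota\alpha\iota=\alpha^{-1}$. Its quotient by $\iota$ is $Y_t$, via $w=u+1/u$ and
$y_1=v(1+u)/u^3$. So $\alpha+\alpha^{-1}$ induces real multiplication by $\sqrt2$ on the
Jacobian of $Y_t$. The form $dw/y_1=(u^2-u)\,du/v$ is an eigenform and has a double
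zero. By \cite{mc} it is a Veech form with trace field $\QQ(\sqrt2)$, and then so is its
pullback to $X_t$. There are only countably many Teichm\"uller curves, so the
nonconstant family $X_t$ lies on a single one.

The factor $U$ belongs to the double covering $X_t\to E_t$, where $E_t$ is the curve
$y^2=Q(w)-t$. It is branched at the two points $\infty_\pm$ above $w=\infty$ and the two
points $R_\pm$ above $w=-2$. Since $y^2-(w^2-2)^2$ is a nonzero constant,
$\infty_+-\infty_-$ is torsion. The function $w+2$ shows that $R_++R_-$ is equivalent to
$\infty_++\infty_-$. Hence $\rho(U)\le1$, and Proposition \ref{elliptic} applies.
\end{proof}

\end{document}
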